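\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Coal}{\operatorname{Coal}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title{Random walk in a slowly resampled random environment:\\
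moving valleys, diffusivity and speed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study one-dimensional random walk in a random environment whose sites are resampled independently of each other at a small rate $\eps$, and determine how the trapping of the static model survives as $\eps\downarrow0$. In the Sinai regime we show that, on time scale $1/\eps$ and space scale $\log^2(1/\eps)$, the walk converges to a process that follows the bottom of a moving valley and is a function of the limiting potential alone. The diffusion constant is asymptotic to $D_*\sigma^{-4}\eps\log^4(1/\eps)$, where $\sigma^2$ is the variance of the increments of the potential and $D_*\in(0,\infty)$ is universal. An analogous scaling limit holds for random walk on the slow symmetric exclusion process. In the transient regime with static exponent $\kappa$, the speed is of order $(\eps\log(1/\eps))^{1-\kappa}$ for $\kappa<1$, is of order $1/\log(1/\eps)$ for $\kappa=1$, and tends to the static speed for $\kappa>1$.
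\end{abstract}

\tableofcontents

\section{Introduction, main results and discussion}

\subsection{Background and outline}

One-dimensional Random Walk in Random Environment (RWRE) is governed by traps. When it is recurrent it covers a distance of order $\log^2t$ in time $t$, and when it is transient its speed may vanish. In an environment that changes with time the traps have a finite lifetime, and a basic problem is to describe how the static anomalies give way to ordinary diffusion.

Avena and den Hollander~\cite{AdH} introduced Random Walk in Cooling Random Environment (RWCRE) to examine this problem in a tractable setting. There the \emph{whole} environment is replaced at prescribed times. Avena, Chino, da Costa and den Hollander~\cite{ACCH} analysed its recurrence and its fluctuations. Further regimes are treated in~\cite{ACP,CPX}, and~\cite{AC} is a survey. Martin and Nagel~\cite{MN} replace the whole environment at geometric times and study the speed and the diffusivity as functions of the rate. All these works rest on the fact that the walk is a sum of independent static pieces.

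In the standard dynamic environments the updates are \emph{local}, and no such decomposition exists. The simplest example is the one in which each site is resampled at rate $\eps$ by its own clock. For fixed $\eps$, environments of this type lead to a law of large numbers and a central limit theorem \cite{DL,RV}. The traps then show in the behaviour of the speed and the diffusion constant as $\eps\downarrow0$, which those results do not describe. Avena and Thomann~\cite{AT} simulated this limit, both for independent spin flips and for the exclusion process, and conjectured that the speed tends to the static speed.

In the present paper we identify the scaling limit and the exact asymptotics of the diffusion constant in the recurrent case, and the order of the speed in the transient case. Section~\ref{s:static} collects facts about RWRE and Section~\ref{s:model} defines the model. The main theorems are stated in Section~\ref{s:results}, an auxiliary result is stated in Section~\ref{s:aux}, and Section~\ref{s:disc} contains a discussion and open problems. The proofs occupy Sections~\ref{s:valley}--\ref{s:speed} and Appendix~\ref{s:app}.

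\subsection{RWRE: Basic facts}\label{s:static}

Let $\alpha$ be a non-degenerate probability law on $[\mathfrak c,1-\mathfrak c]$, where $\mathfrak c>0$. We write $\av{\cdot}$ for its average and put $\mu=\alpha^\Z$. To an environment $\omega\in[\mathfrak c,1-\mathfrak c]^\Z$ we attach
\[
\rho(x)=\frac{1-\omega(x)}{\omega(x)},\qquad \xi(x)=\log\rho(x),\qquad V(0)=0,\quad V(x)-V(x-1)=\xi(x).
\]
The function $V$ is the \emph{potential}. RWRE is the walk $Z$ that jumps at rate $1$, and goes from $x$ to $x+1$ with probability $\omega(x)$ and to $x-1$ otherwise. We call $\alpha$ \emph{recurrent} if $\av\xi=0$, and then put $\sigma^2=\av{\xi^2}$. We call $\alpha$ \emph{transient} if $\av\xi<0$, and then put
\[
\kappa=\sup\{p>0\colon \av{\rho^p}<1\}\in(0,\infty].
\]
If $\kappa<\infty$, then $\av{\rho^\kappa}=1$ and $\av{\xi\rho^\kappa}>0$. The case $\av\xi>0$ follows by reflection. By Solomon's theorem~\cite{Sol}, $Z_t/t\to v_0$, where $v_0=(1-\av\rho)/(1+\av\rho)$ if $\alpha$ is transient with $\kappa>1$, and $v_0=0$ in the remaining cases.

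A point $z$ is a \emph{$1$-minimum} of a continuous function $U\colon\R\to\R$ if there are $z_-<z<z_+$ with $U(z)=\min_{[z_-,z_+]}U$ and $U(z_\pm)\ge U(z)+1$. A \emph{$1$-maximum} of $U$ is a $1$-minimum of $-U$. We call $U$ \emph{regular} if its $1$-minima and $1$-maxima alternate and form a discrete set that is unbounded in both directions. In that case, if $z$ is a $1$-minimum and $m$ is the next $1$-maximum, then
\begin{equation}\label{e:slope}
U(m)-U(z)\ge1,\qquad U(z)\le U(x)\le U(m),\qquad U(x)-U(y)\le1\qquad(z\le x\le y\le m),
\end{equation}
and the mirror image holds to the left of $z$. Two-sided Brownian motion is a.s.\ regular (Neveu and Pitman~\cite{NP}). For regular $U$ and $x\in\R$, let $m_-\le x<m_+$ be consecutive $1$-maxima, and let $\beta(U,x)$ be the $1$-minimum between them. Thus $\beta(U,x)$ is the bottom of the valley that contains $x$.

\begin{proposition}[\textbf{Scaling limit of recurrent RWRE} \cite{Sin,Kes}]
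If $\alpha$ is recurrent, then under the annealed law $\sigma^2Z_t/\log^2t$ converges in distribution to $\beta(W_0,0)$, where $W_0$ is a two-sided standard Brownian motion.
\end{proposition}

The limit is called the Sinai--Kesten law. We also need some formulas for the walk on $[a,b]\cap\Z$ reflected at both ends (see e.g.~\cite{Zei}). It is the network walk with conductance $e^{-V(x)}$ on the edge $(x,x+1)$. Its reversible measure $\pi(x)$ is the sum of the conductances at $x$. With $H_x$ the hitting time of $x$,
\begin{gather}
P_x(H_b<H_a)=\frac{\sum_{j=a}^{x-1}e^{V(j)}}{\sum_{j=a}^{b-1}e^{V(j)}},\label{e:ruin}\\
E_xH_{x+1}=1+2\sum_{j=a}^{x-1}e^{V(x)-V(j)},\qquad
E_{x+1}H_x=1+2\sum_{j=x+1}^{b-1}e^{V(x)-V(j)},\label{e:mean}\\
P_a(H_b\le t)\le t\,e^{V(a)-V(b-1)},\qquad P_a(Z_t=y)\le\pi(y)/\pi(a).\label{e:climb}
\end{gather}
The first bound in \eqref{e:climb} follows from \eqref{e:ruin}, because the mean number of jumps from $a$ up to time $t$ is at most $t$. The second follows from the invariance of $\pi$.

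\subsection{Slowly evolving environments}\label{s:model}

\begin{definition}[\textbf{Dynamics}]
Fix $\eps\in(0,1)$. The environment $(\omega_t)_{t\ge0}$ starts from $\mu$ and evolves by one of the following rules, with independent Poisson clocks of rate $\eps$.
\begin{itemize}
\item[(R)] \emph{Resampling}: each site has a clock. When it rings, the value at that site is replaced by a fresh sample from $\alpha$.
\item[(E)] \emph{Exchange}: each edge has a clock. When it rings, the values at its endpoints are swapped.
\end{itemize}
\end{definition}

Both rules preserve $\mu$. If $\alpha$ has two atoms, then (R) is the independent spin-flip system and (E) is the simple symmetric exclusion process. We write $\xi_t$ and $V_t$ for the quantities attached to $\omega_t$.

\begin{definition}[\textbf{Walk}]
Independently of the environment, each site carries a Poisson process of \emph{arrows} of rate $1$, with independent uniform labels in $[0,1]$. A \emph{trajectory} that sits at $x$ when an arrow occurs there at time $t$ jumps to $x+1$ if the label is at most $\omega_t(x)$, and to $x-1$ otherwise. The walk $X=(X_t)_{t\ge0}$ is the trajectory started from $0$ at time $0$. We write $\PP$ and $\EE$ for the joint law of environment and arrows and its expectation.
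\end{definition}

Trajectories keep their order, and they stay together after they meet. Increasing the environment moves all trajectories to the right. \emph{Reflection} at a left (right) endpoint means that the environment there is replaced by $1$ (by $0$). We say that $[a,b]$ is \emph{crossed to the right} during a time interval if some trajectory visits $a$ and later $b$ within that interval. This event is increasing in the environment and depends only on the sites of $[a,b)$. Crossings to the left are defined in the same way.

\begin{proposition}[\textbf{Speed and diffusion constant}]\label{p:fixed}
Under (R), for every $\alpha$ and $\eps$ the limits
\[
v(\eps)=\lim_{t\to\infty}t^{-1}\EE X_t,\qquad D(\eps)=\lim_{t\to\infty}t^{-1}\Var(X_t)
\]
exist and are finite. In particular, $X_t/t\to v(\eps)$ in $L^2$.
\end{proposition}

Statements of this kind are known \cite{DL,RV}. A proof comes as a by-product in Section~\ref{s:mixing}.

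\subsection{Main results}\label{s:results}

Throughout, $h=\log(1/\eps)$. The letters $c,C$ denote positive constants that do not depend on $\eps$ and may change from line to line.

\subsubsection{Moving valleys in the Sinai regime}

Let $\alpha$ be recurrent. The scales of space and time, and the rescaled potential, are
\[
\ell=\fl{h^2/\sigma^2},\qquad
\theta=\begin{cases}1/\eps&\text{for (R)},\\ \ell^2/\eps&\text{for (E)},\end{cases}
\qquad W^\eps_t(x)=h^{-1}V_{\theta t}(\ell x),
\]
with $V$ interpolated linearly between integers. Put $\chi_x=\mathbf 1_{(0,x]}$ for $x\ge0$ and $\chi_x=-\mathbf 1_{(x,0]}$ for $x<0$. Let $W$ be the continuous centred Gaussian field with
\begin{equation}\label{e:cov}
\EE[W_s(x)W_t(y)]=\big(\chi_x,e^{-|t-s|\mathcal A}\chi_y\big)_{L^2(\R)},\qquad
\mathcal A=\begin{cases}\mathrm{Id}&\text{for (R)},\\ -d^2/dx^2&\text{for (E)}.\end{cases}
\end{equation}
Each $W_t$ is a two-sided standard Brownian motion. For (R), $W$ is the Ornstein--Uhlenbeck process on Wiener space. For (E), it is the solution of the additive stochastic heat equation with its value at the origin subtracted.

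To follow a valley of $W$, we let a particle fall to the bottom of its current valley at each multiple of $\delta=2^{-n}$:
\begin{equation}\label{e:scheme}
z_0=\beta(W_0,0),\qquad z_k=\beta(W_{k\delta},z_{k-1}),\qquad B^n_t(W)=z_{\fl{t/\delta}}.
\end{equation}

\begin{theorem}[\textbf{The valley process}]\label{t:valley}
Let $\alpha$ be recurrent, and consider (R) or (E).
\begin{itemize}
\item[\rm(a)] For every $t\ge0$, the limit $B_t=B_t(W)=\lim_{n\to\infty}B^n_t(W)$ exists a.s. Moreover, $B_t\to B_0=\beta(W_0,0)$ in probability as $t\downarrow0$.
\item[\rm(b)] For all $t_1,\dots,t_k>0$, as $\eps\downarrow0$,
\[
\big(W^\eps,\ell^{-1}X_{\theta t_1},\dots,\ell^{-1}X_{\theta t_k}\big)\longrightarrow\big(W,B_{t_1},\dots,B_{t_k}\big)
\]
in distribution, with locally uniform convergence in the first coordinate.
\end{itemize}
\end{theorem}

The law of $B$ does not depend on $\alpha$. Since $B$ is a function of $W$, part (b) is a localisation theorem: the randomness of the arrows disappears in the limit. By part (a), $B$ starts from the Sinai--Kesten law, so it is not a Gaussian process.

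\subsubsection{Diffusivity in the Sinai regime}

The constant $D(\eps)$ is defined by letting $t\to\infty$ first, so it is not determined by Theorem~\ref{t:valley}. The next theorem shows that the two limits can be interchanged.

\begin{theorem}[\textbf{Asymptotics of the diffusion constant}]\label{t:diff}
Let $\alpha$ be recurrent, and consider (R).
\begin{itemize}
\item[\rm(a)] The limit $D_*=\lim_{n\to\infty}n^{-1}\EE B_n^2$ exists and lies in $(0,\infty)$. As $\eps\downarrow0$,
\[
D(\eps)\sim\frac{D_*}{\sigma^4}\,\eps\log^4(1/\eps),\qquad v(\eps)=o\big(\eps\log^2(1/\eps)\big).
\]
\item[\rm(b)] If $\eps\downarrow0$ and $\eps t\to\infty$, then $(X_t-v(\eps)t)/\sqrt{D(\eps)t}$ converges in distribution to a standard normal random variable.
\end{itemize}
\end{theorem}

\subsubsection{Speed in the transient regime}

\begin{theorem}[\textbf{Asymptotics of the speed}]\label{t:speed}
Let $\alpha$ be transient, and consider (R). As $\eps\downarrow0$,
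\[
v(\eps)\asymp\big(\eps\log(1/\eps)\big)^{1-\kappa}\ \text{ if }\kappa<1,\qquad
v(\eps)\asymp\frac1{\log(1/\eps)}\ \text{ if }\kappa=1,\qquad
v(\eps)\to v_0\ \text{ if }\kappa>1.
\]
\end{theorem}

Here $\asymp$ means that the ratio is bounded away from $0$ and $\infty$. No non-lattice condition is needed. Theorems~\ref{t:diff} and~\ref{t:speed} have the following consequence, which was conjectured for spin flips in~\cite{AT}.

\begin{corollary}[\textbf{Continuity at the static model}]
Under (R), $\lim_{\eps\downarrow0}v(\eps)=v_0$ for every $\alpha$.
\end{corollary}

\subsection{Auxiliary properties of the potential}\label{s:aux}

The following facts are proved by standard methods in Appendix~\ref{s:app}.

\begin{proposition}[\textbf{The limiting potential}]\label{p:pot}
Let $\alpha$ be recurrent, consider (R) or (E), and fix $T>0$.
\begin{itemize}
\item[\rm(a)] $W^\eps\to W$ in distribution, locally uniformly on $[0,\infty)\times\R$.
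\item[\rm(b)] Let $\varphi(x)=\int_0^x\psi$ with $\psi$ a Schwartz function. The law of $(W_t+\lambda\varphi)_{t\le T}$ is equivalent to that of $(W_t)_{t\le T}$, and tends to it in total variation as $\lambda\to0$.
\item[\rm(c)] For $j\in\Z$, let $E_j^\pm$ be the event that $|W_t(j+x)-W_t(j)\mp3x|<\frac1{10}$ for all $t\le T$ and $x\in[0,1]$. For each sign, $\PP(E_0^\pm)>0$, and a.s.\ $E_j^\pm$ occurs for infinitely many $j>0$ and infinitely many $j<0$.
\end{itemize}
\end{proposition}

\subsection{Discussion and open problems}\label{s:disc}

\noindent\textbf{Local versus global resampling.}
If the whole environment is replaced every $1/\eps$ units of time, then a recurrent walk makes independent Sinai--Kesten steps of size $\ell$, as in~\cite{ACCH}. Theorem~\ref{t:diff} shows that local resampling gives a diffusion constant of the same order, with the Sinai--Kesten variance replaced by $D_*$. In the transient case the two mechanisms differ in order. A static walk with $\kappa<1$ covers a distance of order $t^\kappa$ in time $t$ \cite{KKS}, which suggests the speed $\eps^{1-\kappa}$. However, the relevant traps consist of order $h$ sites, and a bounded number of updates changes their holding time by a constant factor. They therefore live for a time of order $1/(\eps h)$, which explains the logarithm in Theorem~\ref{t:speed}.

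\medskip\noindent\textbf{The exclusion process.}
Huveneers and Simenhaus~\cite{HS1} proved that a walk on the slow exclusion process is ballistic and Gaussian when $\alpha$ is transient. Theorem~\ref{t:valley} concerns the recurrent case, which they exclude. In~\cite{HS2} they showed that a particle in a Brownian potential that is smoothed by the deterministic heat equation is trapped by its local minima. In our setting the potential stays rough and keeps fluctuating.

\medskip\noindent\textbf{Methods.}
The valleys of $W$ merge and split in an intricate way, and we never analyse these events. We show instead that a slightly tilted potential produces barriers for the walk, and remove the tilt by absolute continuity. Combining a comparison principle with a change of measure is familiar from uniqueness proofs for stochastic equations, see e.g.~\cite{GP}. The ordering of trajectories in dynamic environments is exploited in~\cite{BHT}. For Theorem~\ref{t:diff} we need mixing on time scale $1/\eps$ uniformly in $\eps$, although it takes longer to resample all the sites of a valley. We follow the drift and minorisation scheme for Markov chains~\cite{MT}, with relative entropy in the role of the Lyapunov function. A related use of the environment seen from the particle appears in~\cite{DKL}.

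\medskip\noindent\textbf{Open problems.}
\begin{itemize}
\item (\textbf{Constants}). We do not know the value of $D_*$, and we do not identify the constants in Theorem~\ref{t:speed} for $\kappa\le1$.
\item (\textbf{Residual drift}). If $\xi$ is symmetric, then $v(\eps)=0$. For other recurrent $\alpha$, what is the true order of $v(\eps)$?
\item (\textbf{Long times for exchange}). Our mixing argument does not apply to (E). What is the order of $B_t$ as $t\to\infty$ in that case?
\end{itemize}

\section{Proofs: The valley process}\label{s:valley}

\subsection{Ascents are barriers}

\begin{definition}[\textbf{Ascent}]
Let $a<a'\le b'<b$ and $\gamma\in(0,1)$. The quadruple $(a,a',b',b)$ is a \emph{$\gamma$-ascent} of a function $U$ if
\begin{itemize}
\item[(A1)] $U(b)-U(a)\ge1+\gamma$,
\item[(A2)] $U(x)-U(y)\le1-\gamma$ for $a\le x\le y\le b$,
\item[(A3)] $U\ge U(a)+\gamma$ on $[a',b]$, and $U\le U(b)-\gamma$ on $[a,b']$.
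\end{itemize}
A \emph{$\gamma$-descent} is the mirror image of a $\gamma$-ascent.
\end{definition}

We show that an ascent acts in the same way on the map $\beta$ and on the walk. Both lemmas have mirror versions for descents, with the same proofs.

\begin{lemma}\label{l:beta}
If $(a,a',b',b)$ is a $\gamma$-ascent of a regular function $U$ and $x\le b'$, then $\beta(U,x)\le a'$.
\end{lemma}

\begin{proof}
Put $z=\beta(U,x)$. Suppose that $a'<z\le b$. There is a $z_-<z$ with $U(z_-)\ge U(z)+1$ and $U\ge U(z)$ on $[z_-,z]$. This contradicts (A2) if $z_-\ge a$, and (A3) if $z_-<a$. Suppose next that $z>b$. The $1$-maximum $m$ that precedes $z$ satisfies $m\le x\le b'$. On $[m,z]$ the function $U$ is at most $U(m)$ and has no rise larger than $1$. This contradicts (A1) if $m\le a$, and (A3) if $m>a$.
\end{proof}

We call a time interval \emph{quiet} for a set of sites if it splits into at most $h^9$ \emph{epochs}, with lengths in $[\eps^{-1}h^{-12},\eps^{-1}h^5]$, during each of which the environment on these sites is constant. Consider a deterministic interval of at most $h^3$ sites, and a deterministic time interval with length in $[\eps^{-1}h^{-1},\eps^{-1}h^5]$. The rings that affect these sites form a Poisson process of rate at most $2\eps h^3$. Their mean number is at most $2h^8$. The mean number of rings within $\eps^{-1}h^{-12}$ of another ring or of an endpoint is $O(1/h)$. Hence the time interval is quiet with probability tending to $1$.

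\begin{lemma}\label{l:walk}
Fix $\gamma\in(0,1)$ and let $\eps$ be small. Let $a<a'\le b'<b$ be integers with $b-a\le h^3$. Let $I$ be a time interval that is quiet for $[a,b]$, and suppose that $(a,a',b',b)$ is a $\gamma$-ascent of $V_t/h$ for all $t\in I$. Then, given the environment, the following holds with probability at least $1-\eps^{\gamma/2}$. The interval $[a,b]$ is not crossed to the right during $I$, and every trajectory that is in $(-\infty,b']$ at the start of $I$ is in $(-\infty,a']$ at the end of $I$.
\end{lemma}

\begin{proof}
Let $Y$ be the trajectory that starts from $b'$ at the start of $I$ and is reflected at $a$. By the ordering of trajectories, it suffices to show that $Y$ avoids $b$ and ends in $[a,a']$. We may therefore reflect $Y$ at $b$ as well. Consider an epoch of length $t$ that $Y$ enters at $x\le b'$, and put $N=b-a$. The increments of $V$ are bounded, so \eqref{e:ruin}--\eqref{e:climb} and (A1)--(A3) give
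\begin{align*}
P_x(H_b<H_a)&\le CN\eps^\gamma, & P_x(H_a>t)&\le CN^2\eps^{\gamma-1}/t,\\
P_a(H_b\le t)&\le Ct\eps^{1+\gamma}, & \sup_{s\ge0}P_a(Y_s>a')&\le CN\eps^\gamma.
\end{align*}
Each bound is at most $Ch^{18}\eps^\gamma$. Apply the strong Markov property at $H_a$. Outside an event of probability $Ch^{18}\eps^\gamma$, $Y$ avoids $b$ during the epoch and ends it in $[a,a']\subset[a,b']$. A union bound over the epochs completes the proof.
\end{proof}

\subsection{Construction of the limit}

Fix $T>0$ and $\lambda>0$. Put $\varphi(x)=\int_0^xe^{-y^2}dy$ and $W^\lambda_t=W_t-\lambda\varphi$. By Proposition~\ref{p:pot}(b), the almost sure properties of $W$ on $[0,T+1]$ also hold for $W^\lambda$. In the rest of this section, $z_k$ denotes the scheme \eqref{e:scheme} \emph{applied to $W^\lambda$}, with mesh $\delta=2^{-n}$ and $k\delta\le T$. We let $m_k$ be the first $1$-maximum of $W^\lambda_{k\delta}$ to the right of $z_k$.

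\begin{lemma}[\textbf{A chain of ascents}]\label{l:chain}
Almost surely there is an $R<\infty$ such that all $z_k$ and $m_k$ lie in $[-R,R]$, for all $n$. Moreover, for every small enough $\eta>0$ there is a $\gamma>0$ such that, for all large $n$:
\begin{itemize}
\item[\rm(i)] $(z_k,z_k+\eta,m_k-\eta,m_k)$ is a $\gamma$-ascent of $W_t$ whenever $t\ge0$ and $|t-k\delta|\le\delta$;
\item[\rm(ii)] $0\le m_0-\eta$, and $z_{k-1}+\eta\le m_k-\eta$ for $k\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Confinement.} By Proposition~\ref{p:pot}(c) there are integers $0\le j<j'$ such that, for all $t\le T+1$, the function $W^\lambda_t$ has the $\frac12$-ascent $(j,j+\frac12,j+\frac12,j+1)$ and a similar descent on $[j',j'+1]$. Lemma~\ref{l:beta} gives $z_k\le j+\frac12$ by induction. The maximum of $W^\lambda_{k\delta}$ over $[j,j'+1]$ is attained at a $1$-maximum to the right of $j+\frac12$, so $m_k\le j'+1$. A descent on the negative half-line bounds $z_k$ from below.

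\emph{Choice of parameters.} The point $m_0$ is positive and does not depend on $n$. Take $\eta<m_0$ so small that each $W^\lambda_t$ with $t\le T+1$ oscillates by at most $\frac14$ on subintervals of $[-R,R]$ of length $3\eta$. Then $m_k-z_k>3\eta$ by \eqref{e:slope}. Take $\gamma\le\frac18$ such that $\lambda(\varphi(y)-\varphi(x))\ge2\gamma$ for $x,y\in[-R,R]$ with $y-x\ge\eta$. Take $n$ so large that $|W_t(x)-W_s(x)|\le\gamma/2$ for $|x|\le R$ and $s,t\le T+1$ with $|t-s|\le\delta$. Write $U=W^\lambda_{k\delta}$.

\emph{Proof of (i).} For $z_k\le x\le y\le m_k$,
\[
W_t(y)-W_t(x)\ge U(y)-U(x)+\lambda(\varphi(y)-\varphi(x))-\gamma.
\]
If $y-x\ge\eta$, then the right-hand side is at least $U(y)-U(x)+\gamma$. Together with \eqref{e:slope}, this gives (A1), (A3), and (A2) for such pairs. If $y-x<\eta$, then the right-hand side is at least $-\frac14-\gamma$, which gives the rest of (A2).

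\emph{Proof of (ii).} Put $z=z_{k-1}$ and $U'=W^\lambda_{(k-1)\delta}$. By construction $z<m_k$. Suppose that $m_k-z<2\eta$. Then $z_k<z$ and $U(z)\ge U(m_k)-\frac14$. By \eqref{e:slope}, $U\le U(z)+\frac14$ on $[z_k,z]$, and $U(z_k)\le U(z)-\frac34$. Since $|U-U'|\le\frac1{16}$, it follows that $U'<U'(z)+1$ on $[z_k,z]$ and $U'(z_k)<U'(z)$. This is impossible, because $z$ is a $1$-minimum of $U'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:valley}(a)]
Take $\eta$ and $n$ as in Lemma~\ref{l:chain}, and run the scheme for $W$ with a finer mesh $2^{-n'}$. We claim that after each of its steps at a time in $[k\delta,(k+1)\delta)$, it is at most $z_k+\eta$. Indeed, by induction and (ii) its previous position is at most $m_k-\eta$, so (i) and Lemma~\ref{l:beta} apply. Hence
\begin{equation}\label{e:sandwich}
B^{n'}_t(W)\le B^n_t(W^\lambda)+\eta\qquad(t\le T,\ n'\ge n).
\end{equation}
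Let $\overline B_t$ and $\underline B_t$ be the upper and lower limits of $B^n_t$. Letting $n'\to\infty$, then $n\to\infty$, then $\eta\downarrow0$, we obtain $\overline B_t(W)\le\underline B_t(W^\lambda)$ a.s. By Proposition~\ref{p:pot}(b),
\[
\EE\arctan\overline B_t(W)\le\lim_{\lambda\downarrow0}\EE\arctan\underline B_t(W^\lambda)=\EE\arctan\underline B_t(W).
\]
Therefore $\overline B_t(W)=\underline B_t(W)$ a.s., and the common value is finite by confinement. The same two relations show that $\arctan B_t(W^\lambda)-\arctan B_t(W)$ is non-negative and that its mean tends to $0$. Together with the mirror argument, this gives
\begin{equation}\label{e:tilt}
B_t(W\mp\lambda\varphi)\to B_t(W)\quad\text{in probability as }\lambda\downarrow0.
\end{equation}
Finally, \eqref{e:sandwich} gives $B_t(W)\le B_0(W^\lambda)+\eta$ for $t<\delta$. With its mirror image and \eqref{e:tilt} at time $0$, this shows that $B_t\to B_0$ in probability.
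\end{proof}

\subsection{Convergence of the walk}

\begin{proof}[Proof of Theorem~\ref{t:valley}(b)]
Fix a sequence $\eps\downarrow0$. By Proposition~\ref{p:pot}(a) and Skorokhod's theorem, we may couple the environments with $W$ so that $W^\eps\to W$ locally uniformly a.s. The arrows are taken independent of all these. It suffices to show that $X_{\theta t}/\ell\to B_t(W)$ in probability for each $t\in(0,T]$.

Fix $\lambda,\zeta>0$. Choose deterministic $R$, $\eta\le\zeta$, $\gamma$ and $n$, with $\delta<t$, such that with probability at least $1-\zeta$ the conclusions of Lemma~\ref{l:chain} hold and $B^n_t(W^\lambda)\le B_t(W^\lambda)+\zeta$. Put $k=\fl{t/\delta}$, and cut $[0,t]$ at the times $(j-\frac12)\delta$, $1\le j\le k$, into intervals $I_0,\dots,I_k$.

With probability tending to $1$, each $\theta I_j$ is quiet for $[-R\ell-1,R\ell+1]$. Multiply the $j$-th quadruple in (i) by $\ell$ and round its entries down. For small $\eps$, the result is a $\gamma/2$-ascent of $V_s/h$ for all $s\in\theta I_j$, because $W^\eps\to W$ and rounding changes $V_s/h$ by $O(1/h)$. By (ii), we can apply Lemma~\ref{l:walk} to $\theta I_0,\dots,\theta I_k$ in turn. It gives $X_{\theta t}\le\ell(z_k+\eta)$ with conditional probability tending to $1$. Thus
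\[
\limsup_{\eps\downarrow0}\PP\big(X_{\theta t}/\ell>B_t(W^\lambda)+2\zeta\big)\le\zeta.
\]
The mirror argument gives a lower bound in terms of $B_t(W+\lambda\varphi)$. Now use \eqref{e:tilt}.
\end{proof}

If $\xi$ is symmetric, then so is the law of $X$. Since the law of $B$ does not depend on $\alpha$, it follows that $B_t$ has a symmetric law.

\section{Proofs: Diffusivity}\label{s:diff}

From now on the dynamics is (R), and $\theta=1/\eps$.

\subsection{A criterion for uniform mixing}\label{s:mixing}

In this subsection $\alpha$, $\eps$ and $\ell\in\N$ are arbitrary. Let $\ell M$ be the largest distance from the origin reached during $[0,\theta]$ by the trajectories that start in $[0,\ell)$ at time $0$. For $R\in\N$, let $\Coal_R$ be the event that all trajectories that start in $[-R\ell,R\ell]$ at time $0$ have met by time $\theta$. We use two conditions.
\begin{itemize}
\item[(C1)] $\PP(M>r)\le C_1e^{-r/C_1}$ for all $r\ge0$.
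\item[(C2)] $\EE[g(\omega_0);\Coal_R]\ge c_R>0$ for every measurable $g$ with $0\le g\le1$ and $\int g\,d\mu\ge\frac45$.
\end{itemize}
Define
\[
\Delta_k=\ell^{-1}(X_{(k+1)\theta}-X_{k\theta}),\qquad \Delta_k^*=\ell^{-1}\max_{k\theta\le t\le(k+1)\theta}|X_t-X_{k\theta}|.
\]

\begin{proposition}[\textbf{Uniform mixing}]\label{p:mix}
Suppose that (C1) holds, and that (C2) holds for a certain $R$ that depends only on $C_1$. Then, with constants that depend only on $C_1$ and $c_R$:
\begin{itemize}
\item[\rm(a)] $|\PP(A\cap A')-\PP(A)\PP(A')|\le Ce^{-cn}$ for $A\in\sigma(\Delta_j\colon j<k)$ and $A'\in\sigma(\Delta_j\colon j\ge k+n)$;
\item[\rm(b)] $\PP(\Delta_k^*>r)\le Ce^{-cr}$ for all $k$ and $r$;
\item[\rm(c)] there are $m\in\R$ and $d\ge0$ such that, for all $n$,
\[
|\EE[X_{n\theta}/\ell]-nm|\le C,\qquad|\Var(X_{n\theta}/\ell)-nd|\le C.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Write $X_{n\theta}=\ell q_n+r_n$ with $q_n\in\Z$ and $0\le r_n<\ell$. The pair $S_n=(\omega_{n\theta}(\ell q_n+\cdot),r_n)$ is a Markov chain. Call its kernel $K$. Given $S_n$, the increments of $X$ after time $n\theta$ are independent of the past. For a law $\nu$ of $S_0$, let $\Ent(\nu)$ be the relative entropy $H(\cdot\mid\mu)$ of its environment marginal. The position $r_0$ may depend on the environment in any way. We write $\|\cdot\|$ for total variation distance.

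\paragraph{Entropy is a Lyapunov function.}
In a fixed frame of reference,
\begin{equation}\label{e:shearer}
H(\text{law of }\omega_{n\theta}\mid\mu)\le e^{-n}\Ent(\nu).
\end{equation}
This is Shearer's inequality. Indeed, the sites that have not been resampled form a Bernoulli set of density $e^{-n}$. By convexity, the left-hand side is at most the mean relative entropy of the restriction of $\omega_0$ to this set. Expand the latter by the chain rule on a finite box, and note that each term increases if we condition on all preceding sites. Enlarging the box gives \eqref{e:shearer}.

The variable $M$ is a function of the environment and the arrows. Hence the entropy inequality and (C1) give
\begin{equation}\label{e:M}
\EE_\nu M\le C(1+\Ent(\nu)).
\end{equation}
Let $\nu'$ be the law of $\omega_\theta$, let $p_q=\PP_\nu(q_1=q)$, and let $\nu'_q\le\nu'/p_q$ be the law of $\omega_\theta$ given $q_1=q$. By convexity and the shift invariance of $\mu$,
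\[
\Ent(\nu K)\le\sum_qp_qH(\nu'_q\mid\mu)\le H(\nu'\mid\mu)+\sum_qp_q\log(1/p_q).
\]
The last sum is at most $C+\log(1+\EE_\nu|q_1|)$, and $|q_1|\le M+1$. By \eqref{e:shearer} and \eqref{e:M}, $\Ent(\nu K)\le\frac12\Ent(\nu)+C_0$ for some $C_0$. Therefore
\begin{equation}\label{e:lyap}
\Ent(\nu K^n)\le2^{-n}\Ent(\nu)+2C_0.
\end{equation}
Put $H_*=2C_0+1$. We also note that, since $f\log f\ge-1$,
\begin{equation}\label{e:dom}
\nu_1\le s\nu\quad\Longrightarrow\quad\Ent(\nu_1)\le s(\Ent(\nu)+1)+\log s\qquad(s\ge1).
\end{equation}

\paragraph{Minorisation.}
Start two copies from laws $\nu,\nu'$ with entropies at most $H_*$, and run them in the fixed frame for a time $n_0\theta$. By \eqref{e:shearer} and Pinsker's inequality, we can choose $n_0$ so that both environments are then within distance $\frac1{20}$ of $\mu$. By \eqref{e:M} and \eqref{e:lyap}, we can choose $R$ so that each walk is then in $[-R\ell,R\ell]$ with probability at least $\frac{19}{20}$. Both choices depend only on $C_1$.

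Let $f,f'$ be the densities of the two environments at time $n_0\theta$ with respect to $\mu$. Couple the copies so that the environments agree on an event on which their law is $\min(f,f',1)\mu$. This event has probability at least $\frac9{10}$. Intersect it with the event that both walks are in $[-R\ell,R\ell]$. On the intersection, the common environment has law $g\mu$ with $0\le g\le1$ and $\int g\,d\mu\ge\frac45$. Continue with the same clocks, resampled values and arrows for both copies. By (C2), they coincide at time $(n_0+1)\theta$ with probability at least $c_0=\min(c_R,\frac12)$.

Thus $\nu K^{n_0+1}$ and $\nu'K^{n_0+1}$ have a common part of mass $c_0$. The normalised remainders are at most $2\nu K^{n_0+1}$ and $2\nu'K^{n_0+1}$. By \eqref{e:dom} and \eqref{e:lyap}, their entropies are again at most $H_*$ after a bounded number of steps, so the argument can be iterated. A general law has entropy at most $H_*$ after $\lceil\log_2(1+\Ent(\nu))\rceil$ steps. We conclude that
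\begin{equation}\label{e:geom}
\|\nu K^n-\nu'K^n\|\le C\big(1+\Ent(\nu)+\Ent(\nu')\big)e^{-cn}.
\end{equation}

\paragraph{Consequences.}
Under $\PP$, the law $\nu_k$ of $S_k$ has entropy at most $2C_0$. By \eqref{e:dom}, the law of $S_k$ given $A$ has entropy at most $C/\PP(A)$. Applying \eqref{e:geom} to these two laws and multiplying by $\PP(A)$ gives (a). Also,
\begin{equation}\label{e:cauchy}
\|\nu_k-\nu_{k'}\|\le Ce^{-ck}\qquad(k'\ge k).
\end{equation}

For (b), let $r\in\N$. If $k\le r$ is the first index with $\Delta_k^*>r$, then $|q_k|\le r^2+1$, and the translate of $M$ to the space-time point $(\ell q_k,k\theta)$ exceeds $r-1$. A union bound and (C1) give $\PP(\max_{k\le r}\Delta^*_k>r)\le Cr^3e^{-cr}$. For $k>r$, compare $\nu_k$ with $\nu_r$ by means of \eqref{e:cauchy}.

By (a), (b) and the covariance inequality for strongly mixing sequences~\cite{IL}, we have $|\Cov(\Delta_k,\Delta_{k+j})|\le Ce^{-cj}$. By \eqref{e:cauchy} and (b), $\EE\Delta_k$ and $\Cov(\Delta_k,\Delta_{k+j})$ converge as $k\to\infty$, with errors at most $Ce^{-ck}$ uniformly in $j$. The error for the covariance is therefore at most $Ce^{-c(k+j)}$. Summation gives (c).
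\end{proof}

By (b) and (c), the limits that define the speed and the diffusion constant exist, and
\begin{equation}\label{e:vD}
v(\eps)=m\ell\eps,\qquad D(\eps)=d\ell^2\eps.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:fixed}]
Fix $\eps$ and take $\ell=1$. Condition (C1) holds because the number of jumps is Poisson. For (C2), require that the only arrows in $[-R,R]\times[0,\theta]$ occur at $-R,\dots,R-1$, one at each site and in this order, with labels at most $\mathfrak c$. This event has positive probability, is independent of $\omega_0$, and implies $\Coal_R$.
\end{proof}

\subsection{Verification of the criterion in the Sinai regime}

\begin{lemma}\label{l:verify}
Let $\alpha$ be recurrent and $\ell=\fl{h^2/\sigma^2}$. Then (C1) holds for all small $\eps$ with one constant $C_1$. For each $R$ there is a $c_R>0$ such that (C2) holds for all small $\eps$.
\end{lemma}

\begin{proof}
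By Proposition~\ref{p:pot}(a,c), with probability bounded away from $0$ the quadruple $(0,\fl{\ell/2},\fl{\ell/2},\ell)$ is a $\frac12$-ascent of $V_t/h$ for all $t\le\theta$. By Lemma~\ref{l:walk}, there is a $p>0$ such that $[0,\ell]$ is not crossed to the right during $[0,\theta]$ with probability at least $p$. The corresponding events for the intervals $[j\ell,(j+1)\ell]$ are independent. Hence $r$ consecutive such intervals are crossed with probability at most $(1-p)^r$. The same holds for crossings to the left, and (C1) follows.

\paragraph{A change of measure.}
Fix $R$, and put $N=R'\ell$ for an integer $R'>R$. Let $G$ be the event that, during $[0,\theta]$, $[R\ell,N]$ is not crossed to the right and $[-N,-R\ell]$ is not crossed to the left. Choose $R'$ so that $\PP(G)\ge\frac9{10}$ for small $\eps$.

For a constant $\zeta>0$, define $\QQ$ by changing the law of the values that are drawn at rings during $[0,\theta]$. We use $(1+\zeta\xi/h)\alpha$ at the sites of $(0,N]$, and $(1-\zeta\xi/h)\alpha$ at the sites of $[-N,0]$. The law of $\omega_0$ is unchanged. The number of these rings is Poisson with mean $2N+1$, so
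\begin{equation}\label{e:chi}
\EE\big[(d\QQ/d\PP)^2\big]=\exp\big((2N+1)\zeta^2\sigma^2/h^2\big)\le\exp(3R'\zeta^2).
\end{equation}
The change makes the environment stochastically smaller on $(0,N]$ and larger on $[-N,0]$. Therefore $\QQ(G)\ge\PP(G)\ge\frac9{10}$.

Put $t_0=\theta-\eps^{-1/2}$. Under $\QQ$ the variables $\xi_{t_0}(x)$ are independent. By Donsker's theorem, $V_{t_0}(\ell x)/h$ converges on $[-R',R']$ to $W_0(x)+(1-e^{-1})\zeta|x|$. We can therefore fix $\zeta$ so large that, for small $\eps$, with $\QQ$-probability at least $\frac9{10}$,
\begin{equation}\label{e:funnel}
V_{t_0}(x)-V_{t_0}(y)\le h/4\quad\text{whenever $|y|\le N$ and $x$ lies between $0$ and $y$.}
\end{equation}
With probability tending to $1$, no clock in $[-N,N]$ rings during $[t_0,\theta]$.

\paragraph{Coalescence in a single valley.}
Consider the static walk on $[-N,N]$, reflected at both ends, in a potential that satisfies \eqref{e:funnel}. For every edge between $0$ and $y$, $\pi(y)$ is at most $C\eps^{-1/4}$ times its conductance. By Cauchy--Schwarz, for every $f$,
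\[
\sum_y\pi(y)(f(y)-f(0))^2\le CN^2\eps^{-1/4}\sum_xe^{-V_{t_0}(x)}(f(x+1)-f(x))^2.
\]
So the spectral gap is at least $c\eps^{1/4}N^{-2}$. The stationary probabilities are at least $e^{-CN}$. After time $\eps^{-1/2}$, the distance to equilibrium is thus at most $\exp(CN-c\eps^{-1/4}N^{-2})$ from every starting point. The reflected trajectories from $-N$ and $N$ are ordered, so the probability that they differ at that time is at most the difference of their means. This tends to $0$.

On $G$, the trajectories from $[-R\ell,R\ell]$ stay in $(-N,N)$, so they do not feel the reflection. Hence $\QQ(\Coal_R)\ge\frac34$ for small $\eps$. For $g$ as in (C2), it follows that $\EE_\QQ[g(\omega_0);\Coal_R]\ge\frac12$. Cauchy--Schwarz and \eqref{e:chi} now give (C2) with $c_R=\frac14\exp(-3R'\zeta^2)$.
\end{proof}

\subsection{Interchange of limits}

\begin{proof}[Proof of Theorem~\ref{t:diff}]
By Lemma~\ref{l:verify}, Proposition~\ref{p:mix} holds with constants that do not depend on $\eps$. Write $m_\eps$ and $d_\eps$ for the numbers in its part (c).

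\paragraph{Convergence of the constants.}
By Theorem~\ref{t:valley} and Proposition~\ref{p:mix}(b), the moments of $X_{n\theta}/\ell$ converge to those of $B_n$. Also $\EE B_n=0$ by symmetry. Hence, for every $n$,
\[
\limsup_{\eps\downarrow0}|m_\eps|\le C/n,\qquad
\limsup_{\eps\downarrow0}\big|d_\eps-n^{-1}\EE B_n^2\big|\le C/n.
\]
It follows that $m_\eps\to0$, that $d_\eps$ has a finite limit $D_*$, and that
\begin{equation}\label{e:Bn}
|\EE B_n^2-nD_*|\le C.
\end{equation}
By \eqref{e:vD}, this proves (a), except for the positivity of $D_*$.

\paragraph{Positivity.}
Suppose that $D_*=0$. By \eqref{e:Bn}, there is an $L\in\N$ such that, for each $n$ and all small enough $\eps$, $\PP(|X_{n\theta}|\ge L\ell)\le\frac1{10}$. Consider the trajectories that start from $-L\ell$ and $L\ell$ at time $0$. Let $A_n$ be the event that at time $n\theta$ they lie in $(-2L\ell,0)$ and $(0,2L\ell)$, respectively. Then $\PP(A_n)\ge\frac45$. Apply (C2) on the time interval $[n\theta,(n+1)\theta]$, with $R=2L$ and $g=\PP(A_n\mid\omega_{n\theta})$. By the Markov property, the two trajectories meet for the first time in $(n\theta,(n+1)\theta]$ with probability at least $c_{2L}$. These events are disjoint for different $n$. Taking more than $1/c_{2L}$ values of $n$, and then $\eps$ small, we reach a contradiction.

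\paragraph{Central limit theorem.}
By Proposition~\ref{p:mix}(b), we may take $t=n\theta$ with $n\to\infty$. We use Bernstein's blocking method~\cite{IL}. Split $\Delta_0,\dots,\Delta_{n-1}$ into alternating long and short blocks, of lengths $p=\fl{n^{1/4}}$ and $q=\fl{\log^2n}$. The short blocks and the final incomplete block have total variance $O(nq/p+p)=o(n)$. By Proposition~\ref{p:mix}(a), replacing the long blocks by independent copies changes the characteristic function by $O(ne^{-cq})=o(1)$. Each long block has variance $pd_\eps+O(1)$ and centred fourth moment $O(p^4)$. Since $d_\eps\to D_*>0$ and $p^3/n\to0$, Lyapunov's condition holds. Proposition~\ref{p:mix}(c) identifies the centring and the scaling, and (b) follows.
\end{proof}

\section{Proofs: Speed}\label{s:speed}

In this section $\alpha$ is transient and $\eps$ is small. Put
\[
u=\frac1{\eps h},\qquad\bar\kappa=\min(\kappa,1),\qquad
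g=\begin{cases}u^{1-\kappa}&\text{if }\kappa<1,\\ h&\text{if }\kappa=1,\\ 1&\text{if }\kappa>1.\end{cases}
\]
We must show that $v(\eps)\asymp1/g$ for $\kappa\le1$, and that $v(\eps)\to v_0$ for $\kappa>1$. Let $\tau(n)$ be the hitting time of $n$ by the trajectory that starts from $0$ at time $0$ and is reflected at $0$. It depends only on the sites of $[0,n)$.

\subsection{Upper bound}

Modify $X$ by reflecting it at each multiple of $n$ from the time when it first gets there. This moves the walk to the right. The passage from $jn$ to $(j+1)n$ uses only the sites of $[jn,(j+1)n)$, and it starts at a time that is determined by the sites to the left of $jn$. The sites are independent and stationary in time, so the passage times are independent copies of $\tau(n)$. Hence
\begin{equation}\label{e:upper}
v(\eps)\le\frac n{\EE\tau(n)},\qquad \EE\tau(n)\ge e^{-\eps nr}\,\EE^{\rm st}[\tau(n)\wedge r]\quad(r>0).
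\end{equation}
Here $\EE^{\rm st}$ refers to the static environment. The second bound comes from the event that no clock in $[0,n)$ rings before time $r$.

For $\kappa>1$, let $\eps\downarrow0$, then $r\to\infty$, then $n\to\infty$. By \eqref{e:mean}, $\EE^{\rm st}\tau(n)/n\to1/v_0$. So $\limsup v(\eps)\le v_0$.

For $\kappa\le1$, take $r=u$ and $n=\lceil Ah\rceil$ with $A$ a large constant. Then $e^{-\eps nr}\ge c$. Let $\Gamma=\max_{0\le i\le j<n}(V(j)-V(i))$. We claim that
\begin{equation}\label{e:igle}
\PP(\Gamma\ge y)\ge cn\,e^{-\kappa y}\qquad(h/3\le y\le h).
\end{equation}
This is a form of Iglehart's estimate~\cite{Igl}. To prove it, let $F_i$ be the event that $V(i+\cdot)-V(i)$ stays positive until it reaches $y$, and reaches $y$ in fewer than $n/2-1$ steps. Under the tilted law $\rho^\kappa\alpha$ the drift is positive, so $F_i$ has tilted probability at least $c$ when $A$ is large. The overshoot is bounded, so $\PP(F_i)\ge ce^{-\kappa y}$. Let $F_i'$ be the event that $V(i)=\min_{[0,i]}V$ and that $V$ has no rise of size $y$ or more in $[0,i]$. Time reversal and the negative drift give $\PP(V(i)=\min_{[0,i]}V)\ge c$. Since $e^{\kappa V}$ is a martingale, $\PP(\Gamma\ge y)\le ne^{-\kappa y}\to0$. Thus $\PP(F_i')\ge c$ for $0\le i\le n/2$. For these $i$, the events $F_i$ and $F_i'$ are independent, and the events $F_i\cap F_i'$ are disjoint subsets of $\{\Gamma\ge y\}$. This proves \eqref{e:igle}.

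By \eqref{e:climb} and monotonicity, the static walk has $\tau(n)\le s$ with quenched probability at most $se^{-\Gamma}$. Therefore
\[
\EE^{\rm st}[\tau(n)\wedge u]\ge\frac12\int_{\sqrt u}^u\PP(\Gamma\ge\log 2s)\,ds\ge cng.
\]
By \eqref{e:upper}, $v(\eps)\le C/g$.

\subsection{The mean passage time of a cell}

For $k\ge0$, define the least favourable environment in the $k$-th time window by
\[
\xi^k(x)=\max_{ku\le t\le(k+1)u}\xi_t(x).
\]
We write $\xi^k(I)=\sum_{x\in I}\xi^k(x)$ for an interval $I$. During this window, every trajectory stays weakly to the right of the trajectory with the same starting point in the static environment $\xi^k$. The variables $\xi^k(x)$ are i.i.d.\ in $x$, and they differ from $\xi_{ku}(x)$ with probability at most $\eps u=1/h$. Hence, for each fixed $p>0$,
\begin{equation}\label{e:mgf}
\EE e^{p\xi^k(x)}\le\av{\rho^p}+C/h.
\end{equation}

\begin{lemma}\label{l:cell}
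Let $L=\fl{u^{0.9\bar\kappa}}$. Then $\EE\tau(L)\le CLg$ if $\kappa\le1$, and $\EE\tau(L)\le(1+o(1))L/v_0$ if $\kappa>1$.
\end{lemma}

\begin{proof}
Sums over $I$ run over the non-empty intervals of sites in $(0,L)$. Put
\[
Z_k=L+2\sum_Ie^{\xi^k(I)},\qquad Y_k=\min(Z_k/u,1).
\]
By \eqref{e:mean}, $Z_k$ bounds the mean time to reach $L$ in the static environment $\xi^k$, from any starting point. Condition on the environment and on $\tau(L)>ku$. The time spent in the $k$-th window before $\tau(L)$ then has mean at most $uY_k$, and the probability that $\tau(L)>(k+1)u$ is at most $Y_k$. So $\EE\tau(L)\le u\sum_{k\ge0}\EE[Y_0Y_1\cdots Y_k]$.

Put $K=\lceil h^3\rceil$ and $q=\EE Y_0+Le^{-(K-1)/h}$. The second term in $q$ bounds the probability that some site of $(0,L)$ is not resampled during $[u,Ku]$. Hence $\EE[Y_0Y_K\cdots Y_{iK}]\le q^i\,\EE Y_0$. We will see that $\EE Y_0\le CLg/u$, so that $Kq\to0$. It then follows that
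\begin{equation}\label{e:twotime}
\EE\tau(L)\le(1+o(1))\,u\,\EE Y_0+u\sum_{k=1}^{K}\EE[Y_0Y_k].
\end{equation}

\paragraph{The case $\kappa>1$.}
By \eqref{e:mgf}, $u\EE Y_0\le\EE Z_0\le(1+o(1))L/v_0$. Fix $1<p<\min(\kappa,2)$. Minkowski's inequality gives $\EE Z_0^p\le CL^p$. Thus $\EE[Y_0Y_k]\le\EE Y_0^2\le C(L/u)^p$, and the last term in \eqref{e:twotime} is $o(L)$.

\paragraph{The case $\kappa\le1$: one window.}
Put $f(y)=\min(e^y,1)$ and $F_k=\sum_If(\xi^k(I)-\log u)$. Then $Y_k\le L/u+2F_k$. Since $KLg/u\to0$, it suffices to prove that
\begin{equation}\label{e:F}
\EE F_0\le CLg/u,\qquad\sum_{k=1}^K\EE[F_0F_k]\le CLg/u.
\end{equation}
We have $f(y)\le e^{\kappa y/2}$, and $\EE e^{\kappa\xi^0(x)/2}\le1-c$ by \eqref{e:mgf}. For a large constant $A$, intervals longer than $Ah$ therefore contribute at most $\eps$ to either quantity in \eqref{e:F}, which is negligible. From now on all intervals have length at most $Ah$.

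We use the following renewal bound. If $(S_j)$ is a random walk with steps bounded by $C$ and mean at least $c$, then
\begin{equation}\label{e:green}
\sup_{y\in\R}\sum_{j\ge0}\PP(S_j\in[y,y+1])\le C'.
\end{equation}
Tilt the law of each $\xi^0(x)$ by $e^{\kappa\xi^0(x)}$, and write $\tilde\EE$ for the tilted expectation. The tilted mean is at least $c$. For $|I|=j$, put $y=\xi^0(I)-\log u$. By \eqref{e:mgf},
\[
\EE f(y)\le(1+C/h)^j\,u^{-\kappa}\,\tilde\EE\min\big(e^{(1-\kappa)y},e^{-\kappa y}\big).
\]
The first factor is bounded. The sum over $j\le Ah$ of the last factor is at most $C$ if $\kappa<1$, by \eqref{e:green}, and at most $Ah$ if $\kappa=1$. There are at most $L$ left endpoints, so the first bound in \eqref{e:F} follows.

\paragraph{The case $\kappa\le1$: two windows.}
Expand $F_0F_k$ as a sum over pairs $(I,I')$. By independence, disjoint pairs contribute at most $K(\EE F_0)^2=o(Lg/u)$ to the second quantity in \eqref{e:F}. There are $O(Lh^3)$ intersecting pairs. For such a pair, put
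\[
j=|I\cap I'|,\qquad r=|I\triangle I'|,\qquad z=\xi^0(I)+\xi^k(I')-2\log u.
\]
Its term is at most $\EE\min(e^{\kappa z},1)$. Tilt by $e^{\kappa z/2}$, which keeps the sites independent, and again write $\tilde\EE$ for the tilted expectation. Then
\begin{equation}\label{e:pair}
\EE\min(e^{\kappa z},1)\le u^{-\kappa}\,M_k^j\,(1-c)^r\,\tilde\EE e^{-\kappa|z|/2},\qquad M_k=\EE e^{\kappa(\xi^0(x)+\xi^k(x))/2}.
\end{equation}
The variables $\xi_0(x)$ and $\xi_{ku}(x)$ are equal if the clock at $x$ does not ring in between, which has probability $e^{-k/h}$, and are independent otherwise. Since $\av{\rho^\kappa}=1$ and $\av{\rho^{\kappa/2}}<1$,
\[
M_k\le1-c\min(k/h,1)+C/h.
\]
In particular $M_k^j\le C$. Let $c_1,c_2$ be small constants. In each of the following cases, the term of the pair is at most $Cu^{-\kappa-c}$:
\begin{itemize}
\item $j,r\le c_1h$, because then $z\le-\frac32\log u$;
\item $r>c_1h$, by the factor $(1-c)^r$ in \eqref{e:pair};
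\item $j>c_1h$ and $k>c_2h$, by the factor $M_k^j$.
\end{itemize}
Summed over pairs and over $k\le K$, these cases contribute $o(Lu^{-\kappa})$.

In the remaining case $j>c_1h$ and $k\le c_2h$, so $M_k^j\le Ce^{-ck}$. The law of $\xi^0(x)+\xi^k(x)$ is within total variation distance $c_2+2/h$ of the law of $2\xi$. Its tilted mean is therefore at least $c$ if $c_2$ is small. Fix the left endpoint of $I\cap I'$, the lengths of the two pieces of $I\triangle I'$, and the interval to which each piece belongs. As $j$ varies, $z$ has the law of a random walk at time $j$ plus an independent variable. By \eqref{e:green}, $\sum_j\tilde\EE e^{-\kappa|z|/2}\le C$. The factor $(1-c)^r$ makes the sum over the two lengths finite. This case thus contributes at most $CLu^{-\kappa}\sum_ke^{-ck}\le CLg/u$, which completes the proof of \eqref{e:F}.
\end{proof}

\subsection{Lower bound}

It remains to show that the walk passes through successive cells of length $L$ almost as fast as a reflected walk. Put
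\[
T=h^3/\eps,\qquad T_0=h^2/\eps,\qquad T'=T+T_0,\qquad b=\fl{u^{\bar\kappa/100}},\qquad w=u^{1-\bar\kappa/5}.
\]
Note that $w=o(Lg)$. With $p=0.9\bar\kappa$, \eqref{e:mgf} gives
\begin{equation}\label{e:chern}
\PP(\xi^k(I)>y)\le e^{-py}(1-c)^{|I|}\qquad(y\in\R).
\end{equation}

\paragraph{No backtracking.}
Let $\mathcal N$ be the event that no interval $[x-b,x]$ with $|x|\le\eps^{-2}$ is crossed to the left during $[0,T']$. We claim that
\begin{equation}\label{e:N}
\PP(\mathcal N^c)\le\eps^{10}.
\end{equation}
Put $n=\fl{h^2}$. By \eqref{e:chern}, the following holds with probability tending to $1$: for all $k\le T'/u$ and all intervals $I\subset(0,4n]$, we have $\xi^k(I)\le h/2$, and $\xi^k(I)\le-2h$ if $|I|\ge n$. On this event, $(0,n,3n,4n)$ is a $\frac12$-descent of $V_t/h$ for all $t\le T'$. By Lemma~\ref{l:walk}, $[0,4n]$ is crossed to the left during $[0,T']$ with probability at most $\frac12$. An interval of length $b$ contains at least $b/(5h^2)$ disjoint translates of this block, and they are independent. A union bound over $x$ gives \eqref{e:N}.

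\paragraph{Passing the boundaries of the cells.}
Put $O_j=[jL-b,jL+b]$ for $0\le j\le T/w$. By \eqref{e:chern}, the probability that $\xi^k(I)>\frac12\log u$ for some $k\le T'/u$, some $j$ and some interval $I\subset O_j$ is at most $Ch^8u^{0.21\bar\kappa-0.45\bar\kappa}$, which tends to $0$. Outside this event, \eqref{e:mean} shows that in each $\xi^k$ the walk reflected at $jL-b$ reaches $jL+b$ in mean time at most $u^{0.6}$, from every point of $O_j$.

Divide each time window into equal \emph{slots} with length in $[w/4,w/2]$. Let $G$ be the event that $\mathcal N$ occurs and that, for every $j\le T/w$ and every slot in $[0,T]$, the trajectory started from $jL-b$ at the start of the slot and reflected there reaches $jL+b$ within the slot. Since $w\ge u^{0.8}$, Markov's inequality applied repeatedly bounds each failure probability by $\exp(-cu^{0.2})$. Hence $\PP(G)\to1$.

\paragraph{Comparison with a renewal process.}
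Put $s_0=0$ and $s_{j+1}=s_j+w+\tau_j$. Here $\tau_j$ is the time needed to reach $(j+1)L$ by the trajectory that starts from $jL$ at time $s_j+w$ and is reflected at $jL$. As in \eqref{e:upper}, the $\tau_j$ are independent copies of $\tau(L)$. Let $J=\max\{j\colon s_j\le T\}$, and note that $J\le T/w$.

On $G$, the walk $X$ visits $jL$ by time $s_j$ for all $j\le J$. To see this by induction, suppose that it holds for some $j<J$. By $\mathcal N$, $X$ stays strictly to the right of $jL-b$ after time $s_j$. It therefore stays weakly to the right of any trajectory that is started and reflected at $jL-b$ after that time. Since $[s_j,s_j+w]$ contains a slot, $X$ visits $jL+b$ by time $s_j+w$. From then on it stays strictly to the right of $jL$, so it visits $(j+1)L$ by time $s_{j+1}$.

Thus $X_T\ge LJ-b$ on $G$, and $X_T\ge-b$ on $\mathcal N$. The number of jumps of $X$ is Poisson, so \eqref{e:N} and Cauchy--Schwarz give
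\[
\EE X_T\ge L\,\EE[J;G]-b-1.
\]
By Wald's identity, $\EE J+1\ge T/(w+\EE\tau(L))$, and the right-hand side tends to infinity by Lemma~\ref{l:cell}. Since $\PP(J\ge i+j)\le\PP(J\ge i)\PP(J\ge j)$, the variables $J/\EE J$ are uniformly integrable. So $\EE[J;G]\sim\EE J$. Using also $b=o(T/g)$, we obtain
\begin{equation}\label{e:XT}
\EE X_T-b-1\ge(1-o(1))\frac{LT}{w+\EE\tau(L)}.
\end{equation}

\paragraph{From a finite horizon to the speed.}
For $k\ge1$, put $x_k=X_{kT'-T_0}$. Condition on the past up to time $kT'-T_0$. With probability at least $1-\eps^{10}$, all sites within distance $2\eps^{-2}$ of $x_k$ are resampled before time $kT'$. On this event, the environment on these sites from time $kT'$ on is stationary and independent of that past. This has two consequences.
\begin{itemize}
\item The translate $\mathcal N_k$ of $\mathcal N$ to the space-time point $(x_k,kT')$ fails with probability $O(\eps^{10})$.
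\item The displacement during $[kT',kT'+T]$ of the trajectory started from $x_k-b$ at time $kT'$ can be coupled to agree with a copy of $X_T$, except with probability $O(\eps^{10})$.
\end{itemize}
Let $k\ge2$. The event $\mathcal N_{k-1}\cap\{|x_k-x_{k-1}|\le\eps^{-2}\}$ has probability $1-O(\eps^{10})$, and on it $X_{kT'}\ge x_k-b$. On this event $X$ stays weakly to the right of the trajectory just mentioned. All the displacements involved have second moment at most $\eps^{-3}$. So Cauchy--Schwarz gives
\[
\EE[x_{k+1}-x_k]\ge\EE X_T-b-1.
\]
Sum over $k$ and use \eqref{e:XT} and $T'\sim T$. We find that
\[
v(\eps)\ge\frac{\EE X_T-b-1}{T'}\ge(1-o(1))\frac L{w+\EE\tau(L)}.
\]
By Lemma~\ref{l:cell}, this is at least $c/g$ for $\kappa\le1$, and at least $v_0-o(1)$ for $\kappa>1$. The proof of Theorem~\ref{t:speed} is complete.\qed

\appendix
\section{The limiting potential}\label{s:app}

This appendix contains the proof of Proposition~\ref{p:pot}.

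\paragraph{Labels.}
Give the value at $(x,t)$ a label $\Lambda_t(x)$. For (R), the label is $x$ together with the number of rings at $x$ up to time $t$. For (E), it is the initial position of that value. Given the clocks, the values of $\xi$ attached to different labels are i.i.d., centred and bounded. For intervals $I,J$ of sites and $s\le t$, let $N$ be one of the counts
\[
|\Lambda_{\theta s}(I)\cap\Lambda_{\theta t}(J)|,\qquad|\Lambda_{\theta s}(I)\setminus\Lambda_{\theta t}(I)|.
\]
For (R), $N$ is a sum of independent indicators. For (E), it is a sum of occupation variables of the exclusion process started from the deterministic configuration $\mathbf 1_I$. By Liggett's inequality \cite[Proposition~VIII.1.7]{Lig}, the expectation of a product of distinct such variables is at most the product of their expectations. In both cases the $p$-th factorial moment of $N$ is therefore at most $(\EE N)^p$. Hence
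\begin{equation}\label{e:fact}
\Var(N)\le\EE N,\qquad\EE N^p\le C_p(1+\EE N)^p\quad(p\in\N).
\end{equation}

\paragraph{Proof of (a).}
Let $I$ and $J$ consist of the sites in $\ell$ times two fixed bounded intervals $I_0$ and $J_0$. The mean of the first count, divided by $\ell$, converges to $(\mathbf 1_{I_0},e^{-(t-s)\mathcal A}\mathbf 1_{J_0})$. This is immediate for (R). For (E) it is the central limit theorem for a single label, which performs a simple random walk. By \eqref{e:fact}, the count divided by $\ell$ has the same limit in probability. So the conditional covariances of $W^\eps$ given the clocks converge to \eqref{e:cov}. Lindeberg's theorem, applied conditionally, gives convergence of the finite-dimensional distributions.

For tightness, restrict to $s,t\le T$ and $|x|,|y|\le R$. The second count has mean at most $C\ell|t-s|^{1/2}$. Given the clocks, $V_{\theta t}-V_{\theta s}$ at a fixed site is a sum of $2N$ independent centred bounded terms, where $N$ is this count for the interval between the origin and that site. By \eqref{e:fact},
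\[
\EE|W^\eps_t(x)-W^\eps_s(y)|^{2p}\le C_p\big(|t-s|^{1/2}+\ell^{-1}\mathbf 1_{\{s\ne t\}}+|x-y|\big)^p.
\]
For $s,t\in\ell^{-7}\Z$, the right-hand side is at most $C_p(|t-s|^{1/7}+|x-y|)^p$. Kolmogorov's criterion with large $p$ gives tightness of the field interpolated linearly in time between these grid points. In rescaled time, the relevant clocks ring at total rate $O(\ell^3)$. So with probability $1-O(1/\ell)$ there is at most one ring between any two consecutive grid points. One ring changes $W^\eps$ by $O(1/h)$, and (a) follows.

\paragraph{Proof of (b).}
Write $\mathcal W_t(f)=\int f\,dW_t$, and consider the Gaussian variable
\[
Y=\frac12\Big(\mathcal W_0(\psi)+\mathcal W_T(\psi)+\int_0^T\mathcal W_s(\mathcal A\psi)\,ds\Big).
\]
For $t\le T$ we have $\int_0^Te^{-|t-s|\mathcal A}\mathcal A\psi\,ds=2\psi-e^{-t\mathcal A}\psi-e^{-(T-t)\mathcal A}\psi$. Hence $\Cov(Y,W_t(x))=(\psi,\chi_x)=\varphi(x)$. By the Cameron--Martin theorem, the law of $W+\lambda\varphi$ on $[0,T]$ has density $\exp(\lambda Y-\frac12\lambda^2\Var(Y))$ with respect to that of $W$. This density is positive and tends to $1$ in $L^1$ as $\lambda\to0$.

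\paragraph{Proof of (c).}
A centred Gaussian measure on $C([0,T]\times[0,1])$ gives positive mass to every ball around $0$. Applying (b) with $\psi=\pm3$ on $[0,1]$, we get $\PP(E_0^\pm)>0$. The fields $(W_t(j+x)-W_t(j))_{t\le T,\,x\in[0,1]}$, $j\in\Z$, form a stationary Gaussian sequence whose covariances tend to $0$. This sequence is therefore ergodic, and the claim follows from the ergodic theorem.\qed

\begin{thebibliography}{99}

\bibitem{ACCH} L.~Avena, Y.~Chino, C.~da Costa and F.~den Hollander, Random walk in cooling random environment: recurrence versus transience and mixed fluctuations, arXiv:1903.09200.

\bibitem{AC} L.~Avena and C.~da Costa, A cohesive account on the ergodic behaviours and scaling limits of random walks in cooling random environments, arXiv:2603.22652.

\bibitem{ACP} L.~Avena, C.~da Costa and J.~Peterson, Gaussian, stable, tempered stable and mixed limit laws for random walks in cooling random environments, arXiv:2108.08396.

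\bibitem{AdH} L.~Avena and F.~den Hollander, Random walks in cooling random environments, in: \emph{Sojourns in Probability Theory and Statistical Physics III}, Springer, 2019.

\bibitem{AT} L.~Avena and P.~Thomann, Continuity and anomalous fluctuations in random walks in dynamic random environments: numerics, phase diagrams and conjectures, \emph{J.~Stat.\ Phys.}~147 (2012).

\bibitem{BHT} O.~Blondel, M.R.~Hil\'ario and A.~Teixeira, Random walks on dynamical random environments with nonuniform mixing, \emph{Ann.\ Probab.}~48 (2020).

\bibitem{CPX} C.~da Costa, J.~Peterson and Y.~Xie, Limiting distributions for RWCRE in the sub-ballistic regime and in the critical Gaussian regime, arXiv:2307.07622.

\bibitem{DKL} D.~Dolgopyat, G.~Keller and C.~Liverani, Random walk in Markovian environment, \emph{Ann.\ Probab.}~36 (2008).

\bibitem{DL} D.~Dolgopyat and C.~Liverani, Non-perturbative approach to random walk in Markovian environment, \emph{Electron.\ Commun.\ Probab.}~14 (2009).

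\bibitem{GP} I.~Gy\"ongy and E.~Pardoux, On quasi-linear stochastic partial differential equations, \emph{Probab.\ Theory Related Fields}~94 (1993).

\bibitem{HS1} F.~Huveneers and F.~Simenhaus, Random walk driven by the simple exclusion process, \emph{Electron.\ J.~Probab.}~20 (2015).

\bibitem{HS2} F.~Huveneers and F.~Simenhaus, Evolution of a passive particle in a one-dimensional diffusive environment, arXiv:2012.08394.

\bibitem{IL} I.A.~Ibragimov and Yu.V.~Linnik, \emph{Independent and Stationary Sequences of Random Variables}, Wolters-Noordhoff, 1971.

\bibitem{Igl} D.L.~Iglehart, Extreme values in the GI/G/1 queue, \emph{Ann.\ Math.\ Statist.}~43 (1972).

\bibitem{Kes} H.~Kesten, The limit distribution of Sinai's random walk in random environment, \emph{Physica~A}~138 (1986).

\bibitem{KKS} H.~Kesten, M.V.~Kozlov and F.~Spitzer, A limit law for random walk in a random environment, \emph{Compositio Math.}~30 (1975).

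\bibitem{Lig} T.M.~Liggett, \emph{Interacting Particle Systems}, Springer, 1985.

\bibitem{MN} R.~Martin and J.~Nagel, Random walk in a regenerating random environment, arXiv:2610.11919.

\bibitem{MT} S.P.~Meyn and R.L.~Tweedie, \emph{Markov Chains and Stochastic Stability}, Springer, 1993.

\bibitem{NP} J.~Neveu and J.~Pitman, Renewal property of the extrema and tree property of the excursion of a one-dimensional Brownian motion, in: \emph{S\'eminaire de Probabilit\'es XXIII}, Springer, 1989.

\bibitem{RV} F.~Redig and F.~V\"ollering, Random walks in dynamic random environments: a transference principle, \emph{Ann.\ Probab.}~41 (2013).

\bibitem{Sin} Ya.G.~Sinai, The limiting behavior of a one-dimensional random walk in a random medium, \emph{Theory Probab.\ Appl.}~27 (1982).

\bibitem{Sol} F.~Solomon, Random walks in a random environment, \emph{Ann.\ Probab.}~3 (1975).

\bibitem{Zei} O.~Zeitouni, Random walks in random environment, in: \emph{Lectures on Probability Theory and Statistics}, Lecture Notes in Math.~1837, Springer, 2004.

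\end{thebibliography}

\end{document}
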